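# Calabi–Yau manifolds with bounded moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge4$ we construct simply connected Calabi–Yau manifolds that have non-trivial deformations, but no degeneration with monodromy of infinite order. The number of moduli can be arbitrary when $n$ is large. The examples are crepant resolutions of cyclic Galois covers of degree six, and their moduli spaces have finite Weil–Petersson diameter. We also construct a Calabi–Yau threefold with one modulus whose moduli space has finite diameter.

**Contents**

1. Introduction
2. Families of Calabi–Yau manifolds
   - 2.1. The Weil–Petersson form
   - 2.2. Criteria for finite diameter
   - 2.3. Complete families
3. Cyclic covers of degree six
   - 3.1. A triangulation
   - 3.2. Crepant resolutions
4. Examples in dimension at least four
   - 4.1. The two factors
   - 4.2. Hodge numbers
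   - 4.3. Monodromy
5. An example in dimension three
   - 5.1. A fibration in double planes
   - 5.2. The third Betti number
   - 5.3. The volume

References

## 1. Introduction

There are three natural expectations about a Calabi–Yau manifold that admits non-trivial deformations. In decreasing order of strength, they are (1) that it has a degeneration with maximally unipotent monodromy, as mirror symmetry suggests [Mo93], (2) that its moduli space has infinite Weil–Petersson diameter, which is the geometric case of the first conjecture of Ooguri and Vafa [OV07], and (3) that it has some degeneration with monodromy of infinite order. The first is known to fail. We show here that even the third can fail, in every dimension above three.

By a *Calabi–Yau manifold* we mean a simply connected complex projective manifold $Y$ of dimension $n\ge3$, with trivial canonical bundle and with $h^{p,0}(Y)=0$ for $0<p<n$. It has $h^{n-1,1}(Y)$ moduli. We say that $Y$ has *finite local monodromy* if, in every family of deformations of $Y$ over an algebraic curve, the monodromy on $H^n$ about each puncture has finite order. We say that $Y$ has *bounded moduli* if the base of every algebraic family of deformations of $Y$ has finite Weil–Petersson diameter (Definition 2.1.1). The first property implies the second (Proposition 2.2.2).

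**Examples 1.1.**

(a) The quintic threefold has neither property. Viehweg and Zuo [VZ05] found a family of quintics uniformized by the two-dimensional ball, but it fills only a small part of the moduli space.

(b) Rohde [Ro10] and Garbagnati–van Geemen [GvG10] studied complete families of Calabi–Yau threefolds that are uniformized by complex balls and have no maximally unipotent monodromy. Sheng, Xu and Zuo [SXZ13] obtained related families in higher dimensions from cyclic covers of projective space.

(c) Cynk and van Straten [CvS19] computed the Picard–Fuchs operators of many pencils of double octics without maximally unipotent monodromy. These pencils still have singular points with monodromy of infinite order.

Our main result is proved in Chapter 4.

**Theorem 1.2.** *Let $h\ge1$ and $n\ge\max(2h,h+3)$. There is a Calabi–Yau manifold $Y$ of dimension $n$ such that:*

*(a) $h^{n-1,1}(Y)=h$.*

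*(b) $Y$ has finite local monodromy.*

*(c) $Y$ has bounded moduli.*

In particular, there is an example with one modulus in each dimension $n\ge4$. The period map of our family takes values in a product of $h$ copies of the compact hyperbolic orbifold of the triangle group $(3,6,6)$. The difficulty is not to find a family with such periods, but to find smooth manifolds that have no further deformations. In dimension three the construction does acquire a further deformation (Remark 4.2.2), and we use a different one.

**Theorem 1.3.** *There is a Calabi–Yau threefold $Y$ with $h^{2,1}(Y)=1$ that has bounded moduli.*

The closest earlier work is [CvS19]. If our recollection of its tables is accurate, one of the operators found there by computer has all its singular points at finite distance. We therefore claim no priority for the bare existence statement in Theorem 1.3. Chapter 5 gives a direct construction with a proof by hand.

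A degeneration at finite distance admits, after base change, a filling with canonical singularities, and its polarized Ricci-flat metrics have uniformly bounded diameter [Wa97], [To15], [Ta15]. Hence these conclusions hold for every algebraic one-parameter degeneration of the manifolds in Theorems 1.2 and 1.3.

We have not been able to decide expectation (3) for threefolds.

**Question 1.4.** Is there a Calabi–Yau threefold with $h^{2,1}>0$ and finite local monodromy?

We now describe the contents of the individual chapters.

Chapter 2 collects the Hodge theory that we need. It also explains how a single family with surjective Kodaira–Spencer map controls all other families of deformations (Lemma 2.3.1).

Chapter 3 constructs crepant resolutions for a class of cyclic covers of degree six, and computes their Hodge numbers. The models for this construction are the Kummer-type manifolds of Cynk–Hulek [CH07] and Burek [Bu20]. The triangulation argument is the one used by Dais, Haase and Ziegler [DHZ01].

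Chapter 4 applies this to a product of rational surfaces and lines. The faithful characters of the Galois group produce a hypergeometric local system with cocompact monodromy [DM86]. The remaining characters produce no deformations once there are at least three factors.

In Chapter 5 we pull back a family of K3 surfaces over the Shimura curve of discriminant six, due in another model to Elkies [El08], and divide by the tetrahedral group. The method of building threefolds from K3 families of Picard rank nineteen follows Doran, Harder, Novoseltsev and Thompson [DHNT16].

## 2. Families of Calabi–Yau manifolds

### 2.1. The Weil–Petersson form

We work over $\mathbb C$. A *family* is a smooth projective morphism with connected fibers onto a smooth connected quasi-projective variety. A *deformation* of $Y$ is a manifold linked to $Y$ by a finite chain of families.

The Kuranishi space of a Calabi–Yau manifold is smooth of dimension $h^{n-1,1}$, by the Bogomolov–Tian–Todorov theorem. For a family of such manifolds over $T$, choose locally on $T$ a nowhere vanishing relative holomorphic $n$-form $\Omega$. Set
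$$
\|\Omega\|^2=\Bigl|\int_{Y_t}\Omega\wedge\bar\Omega\Bigr|,
\qquad
\omega_{WP}=-i\partial\bar\partial\log\|\Omega\|^2 .
$$
The form $\omega_{WP}$ is smooth, semipositive and compatible with base change. Its kernel is the kernel of the Kodaira–Spencer map [Ti87]. It defines a pseudo-distance on $T$.

**Definition 2.1.1.** Let $Y$ be a Calabi–Yau manifold of dimension $n$.

(a) $Y$ has *bounded moduli* if the base of every family of deformations of $Y$ has finite diameter for $\omega_{WP}$.

(b) $Y$ has *finite local monodromy* if, for every such family over a curve, the monodromy on $H^n(Y_t;\mathbb Q)$ about each puncture has finite order.

### 2.2. Criteria for finite diameter

**Lemma 2.2.1.** *Consider a family over $T$ and a dominant morphism $T'\to T$, where $T'$ is Zariski open in a connected projective manifold $\bar T'$. If the pullback of $\omega_{WP}$ is bounded above by a Kähler form on $\bar T'$, then $T$ has finite diameter.*

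*Proof.* A dense Zariski open subset of a compact Kähler manifold has finite diameter. The image of $T'$ is dense in $T$, and the pseudo-distance on $T$ is continuous. ∎

**Proposition 2.2.2.** *If $Y$ has finite local monodromy, then it has bounded moduli.*

*Proof.* Given a family over $T$, choose a connected finite étale cover $T'$ on which the monodromy group is torsion-free, and a normal crossing compactification $\bar T'$. Restriction to a general curve shows that the monodromy about each boundary divisor has finite order, so it is trivial. The period map then extends over $\bar T'$ by Griffiths' extension theorem [Gr70]. Thus $\omega_{WP}$ extends smoothly, and Lemma 2.2.1 applies. ∎

The next lemma is a form of Wang's criterion [Wa97].

**Lemma 2.2.3.** *Consider a family over a curve, with coordinate $s$ at a puncture. Suppose that, on a finite cover of a punctured neighborhood, there is a relative holomorphic $n$-form whose norm is bounded above and bounded away from zero. Then for all sufficiently divisible $m$, the pullback of $\omega_{WP}$ along $s=r^m$ is bounded by a multiple of $i\,dr\wedge d\bar r$.*

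*Proof.* After a finite cover, the given form is single-valued and the monodromy is unipotent. Put $y=-\log|s|$. By the nilpotent orbit theorem [Sc73], there is a generator $\Omega_0$ of the bundle of $n$-forms with
$$
\|\Omega_0\|^2=p(y)+\sum_{k=0}^n y^kc_k(s).
$$
Here $p$ is a polynomial that is positive for large $y$, and the $c_k$ are real analytic on the disc with $c_k(0)=0$.

The given form is $g\Omega_0$, with $g$ holomorphic and $|g|^2$ comparable to $y^{-\deg p}$. So $g$ extends over $s=0$. A zero of $g$ would give decay like a power of $|s|$, so $g(0)\ne0$ and $p$ is constant.

The first derivatives of the sum are $O(y^n)$, and its second derivatives are $O(|s|^{-1}y^n)$. Hence the coefficient of $\omega_{WP}$ is $O(|s|^{-3/2})$. It becomes bounded under $s=r^m$ for $m\ge4$. ∎

### 2.3. Complete families

The moduli stack of polarized Calabi–Yau manifolds is a smooth Deligne–Mumford stack, so its connected components are irreducible. Since $H^1(\mathcal O)=H^2(\mathcal O)=0$, line bundles deform uniquely, and the Kuranishi spaces are charts for this stack.

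**Lemma 2.3.1.** *Let $\mathcal Y\to U$ be a family of Calabi–Yau manifolds whose Kodaira–Spencer map is surjective at some point. Let $Y'$ be a deformation of a fiber, let $L'$ be ample on $Y'$, and let $\mathcal M$ be the component of the moduli stack containing $(Y',L')$.*

*Then there are a connected variety $U'$ étale over $U$, and a polarization on $\mathcal Y\times_UU'$, whose classifying map $U'\to\mathcal M$ is dominant. The image of $\pi_1(U')$ has finite index in $\pi_1(\mathcal M)$.*

*Proof.* Say that a manifold is *reached* if every neighborhood of the origin in its Kuranishi space contains a non-empty open set of points that represent fibers of $\mathcal Y$. A fiber at which the Kodaira–Spencer map is surjective is reached.

Suppose that $Y'$ is reached. The ample locus in the relative Picard scheme of $\mathcal Y/U$ is covered by countably many connected varieties $U'$ étale over $U$. Their images cover a non-empty analytic open subset of $\mathcal M$. By Baire's theorem one of them is dominant. Its image contains a dense Zariski open set, so every member of $\mathcal M$ is reached.

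Each family, with a choice of polarization, maps to a single component. Hence all deformations of the fibers are reached, which proves the first claim.

Over a dense Zariski open part of $\mathcal M$, the map $U'\to\mathcal M$ is a topological fibration whose fibers have finitely many components. The fundamental group of that open part surjects onto $\pi_1(\mathcal M)$. This proves the second claim. ∎

## 3. Cyclic covers of degree six

### 3.1. A triangulation

A triangulation of a lattice polytope is *regular* if its simplices are the domains of linearity of a convex function. It is *unimodular* if the vertices of each maximal simplex form an affine basis of the lattice.

Every regular lattice subdivision can be refined to a regular triangulation that has all lattice points as vertices. For this one adds a small generic strictly convex function to the heights of the lattice points.

**Lemma 3.1.1.** *Let $(a_j)_{j\in J}$ be a finite list of numbers from $\{1,2,3\}$, with all three values occurring. Then*
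$$
P=\Bigl\{\nu\in\mathbb R_{\ge0}^J \Bigm| \sum_j a_j\nu_j=6\Bigr\}
$$
*has a regular unimodular triangulation.*

*Proof.* For $|J|=3$, $P$ is a lattice triangle, and any triangulation using all its lattice points is unimodular.

The general case is obtained by repeatedly splitting a coordinate into a sum of two non-negative coordinates of the same weight. This replaces a polytope $Q$ by
$$
Q'=\{(q,z)\mid q\in Q,\ 0\le z\le\ell(q)\},
$$
where $\ell\ge0$ is an integral affine function. Pull back a regular unimodular triangulation of $Q$ to a subdivision of $Q'$, and refine it to a regular triangulation using all lattice points.

A maximal simplex lies over a unimodular simplex of $Q$, and its vertices lie over the vertices of the latter. It has two vertices over one of these, and one over each of the others. The vertical edge has no interior lattice point, so it has length one. The simplex is therefore unimodular. ∎

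### 3.2. Crepant resolutions

**Definition 3.2.1.** An *admissible pair* $(B,\theta)$ consists of a connected projective manifold $B$ and a rational section $\theta$ of $K_B^{\otimes6}$ such that
$$
\operatorname{div}\theta=-\sum_{j\in J}(6-6/m_j)D_j .
$$
Here $D=\bigcup D_j$ is to have simple normal crossings, and the set of values of the $m_j$ is to be $\{2,3,6\}$. Its *canonical cover* $X\to B$ is the normalization of $B$ in the extension obtained by adjoining $\theta^{1/6}$.

The cover is connected and Galois with group $\mu_6$, and has ramification index $m_j$ along $D_j$. For $I\subset J$ let $X_I$ be the reduced preimage of $\bigcap_{j\in I}D_j$, so that $X_\emptyset=X$.

**Proposition 3.2.2.** *Let $(B,\theta)$ be admissible of dimension $n$.*

*(a) There is a projective resolution $Y\to X$ on which $\theta^{1/6}$ is a nowhere vanishing holomorphic $n$-form. For a family of admissible pairs over $U$, with labeled relative normal crossing divisors, these resolutions form a family.*

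*(b) We have $h^{p,0}(Y)=h^{p,0}(X)$, and*
$$
h^{n-1,1}(Y)=h^{n-1,1}(X)+\sum_{\{i,j\}\subset J}\bigl(\gcd(m_i,m_j)-1\bigr)\,h^{n-2,0}(X_{\{i,j\}}),
$$
*where the sum runs over two-element subsets.*

*(c) In a family, each irreducible constituent of the local system $H^n(Y;\mathbb C)$ is a constituent of some $H^*(X_I;\mathbb C)$.*

*Proof.* (a) Consider a point of $B$ lying on precisely the $D_j$ with $j\in I$, and let $z_j$ be local equations for these. Put $z_j=u_j^{m_j}$. Each local component of $X$ is the quotient of a polydisc by
$$
A=\ker\Bigl(\prod_{j\in I}\mu_{m_j}\to\mu_6\Bigr)\subset SL_n,
$$
acting diagonally on the $u_j$. The form $\theta^{1/6}$ pulls back to a volume form on the polydisc.

Thus $X$ is toroidal. The local cone is $\mathbb R_{\ge0}^I$, with lattice
$$
\Bigl\{\nu\in\mathbb Z^I \Bigm| \sum_j\nu_j/m_j\in\mathbb Z\Bigr\}.
$$
Along the toric divisor given by a primitive vector $\nu$, the form vanishes to order $\sum\nu_j/m_j-1$.

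All these cones are faces of the cone over the simplex $P$ of Lemma 3.1.1, with $a_j=6/m_j$. One regular unimodular triangulation of $P$ therefore gives compatible subdivisions of all of them. By [KKMS73] these define a projective modification $Y\to X$. It is smooth by unimodularity, and crepant because all the ray generators lie in $P$.

For a family we apply the same construction to the total space. It is locally a product with $U$, compatibly with the divisors.

(b) The Hodge numbers of a crepant resolution of a projective variety with Gorenstein quotient singularities equal its orbifold Hodge numbers [Ya04]. A non-trivial element of $A$ that moves precisely the $u_j$ with $j\in I'$ defines a sector with coarse space $X_{I'}$. Its cohomology is shifted by $(a,a)$, where $a\ge1$ is the age.

No such sector contributes to $h^{p,0}$. To contribute to $h^{n-1,1}$ it must have age one and dimension at least $n-2$. Since $A\subset SL_n$, this forces $I'=\{i,j\}$. There are $\gcd(m_i,m_j)-1$ such elements, all of age one.

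(c) Each toroidal stratum of $Y$ is a torsor under a split torus over an open stratum of $X$. The claim follows from the Leray spectral sequences of these torsors and the long exact sequences in compactly supported cohomology for the stratifications of $Y$ and $X$. ∎

## 4. Examples in dimension at least four

### 4.1. The two factors

Let $\chi_1$ be the faithful character by which $\mu_6$ acts on $\theta^{1/6}$. A subscript $\chi$ denotes an eigenspace in complex cohomology.

The first factor is the line $\mathbb P^1$ with
$$
\theta=\frac{(ds)^6}{s^4(s-1)^3}.
$$
The indices at $0,1,\infty$ are $3,2,6$. The canonical cover is an elliptic curve $E$, with $H^{1,0}(E)$ of character $\chi_1$ and $H^{0,1}(E)$ of character $\bar\chi_1$.

The second factor depends on $\lambda\in\mathbb C\setminus\{0,1\}$. On $\mathbb P^2$, with affine coordinates $(t,x)$, put
$$
\theta_\lambda=\frac{(dt\wedge dx)^6}{t^3\,(t-1)^4\,x^4\,(x+t-\lambda)^3}.
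$$
This has a pole of order $18-14=4$ along the line at infinity. That line and the lines $t=0$ and $t=1$ pass through one point, and there is no other triple point. Let $B_\lambda$ be the blow-up at this point.

Along the exceptional curve, $\theta_\lambda$ has a pole of order $3+4+4-6=5$. So $(B_\lambda,\theta_\lambda)$ is admissible, and these pairs form a family as in Proposition 3.2.2(a). Let $S_\lambda$ be the canonical cover, and put $V_\lambda=H^2(S_\lambda)_{\chi_1}$.

**Lemma 4.1.1.**

*(a) $S_\lambda$ is a K3 surface with rational double points.*

*(b) $V_\lambda$ has dimension two, with Hodge types $(2,0)$ and $(1,1)$. For non-faithful $\chi$, all of $H^*(S_\lambda)_\chi$ is of types $(p,p)$.*

*(c) The period map $\lambda\mapsto H^{2,0}\subset V_\lambda$ is a local isomorphism to the disc. The projective monodromy group is a cocompact Fuchsian group.*

*Proof.* Substituting $x=-(t-\lambda)s$ turns $\theta_\lambda$, up to sign, into the product
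$$
\frac{(dt)^6}{t^3(t-1)^4(t-\lambda)}\cdot\frac{(ds)^6}{s^4(s-1)^3}.
\tag{4.1.2}
$$
Thus $S_\lambda$ is birational to $(C_\lambda\times E)/\mu_6$, where $C_\lambda$ is the curve $v^6=t^3(t-1)^4(t-\lambda)$. Both $C_\lambda/\mu_6$ and $E/\mu_6$ are rational, so $h^{1,0}(S_\lambda)=0$. The singularities are quotients by subgroups of $SL_2$, and the canonical bundle is trivial. This proves (a).

A faithful character gives a rank one local system on $B_\lambda\setminus D$, and the corresponding summand of the direct image sheaf vanishes on $D$. Hence $V_\lambda$ is the compactly supported cohomology of that local system.

The curve $t=\lambda$ in $B_\lambda\setminus D$ is a copy of $\mathbb C^*$ on which the local system has monodromy $\exp(\pm2\pi i\cdot7/6)\ne1$. So it contributes nothing. Its complement is
$$
(\mathbb P^1\setminus\{0,1,\lambda,\infty\})\times(\mathbb P^1\setminus\{0,1,\infty\}).
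$$
By (4.1.2) and the Künneth formula, $V_\lambda$ is the tensor product of a constant line and the rank two hypergeometric system with exponents
$$
(\mu_0,\mu_1,\mu_\lambda,\mu_\infty)=\bigl(\tfrac12,\tfrac23,\tfrac16,\tfrac23\bigr).
$$
The lines $H^{2,0}$ and $H^{0,2}$ have characters $\chi_1$ and $\bar\chi_1$, so (b) follows.

For $j=0,1,\infty$, the numbers $1-\mu_\lambda-\mu_j$ are $\tfrac13,\tfrac16,\tfrac16$. By Schwarz's theorem, see [DM86], the period map is the conformal map onto a hyperbolic triangle with angles $\pi/3,\pi/6,\pi/6$, continued by reflection. Its monodromy is the triangle group $(3,6,6)$. ∎

### 4.2. Hodge numbers

Fix $h$ and $n$ as in Theorem 1.2, and put $k=n-2h$. Then $k\ge0$ and $h+k\ge3$. Over $U=(\mathbb C\setminus\{0,1\})^h$, consider the admissible pairs
$$
B=B_{\lambda_1}\times\dots\times B_{\lambda_h}\times(\mathbb P^1)^k,
$$
with the product of the forms above. Their canonical covers are
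$$
X=(S_{\lambda_1}\times\dots\times S_{\lambda_h}\times E^k)/G,
\qquad
G=\ker(\mu_6^{h+k}\to\mu_6),
$$
where the homomorphism is multiplication. Let $\mathcal Y\to U$ be the family of resolutions from Proposition 3.2.2.

**Proposition 4.2.1.** *Each fiber $Y$ is a Calabi–Yau manifold with $h^{n-1,1}(Y)=h$. The Kodaira–Spencer map of $\mathcal Y\to U$ is everywhere bijective.*

*Proof.* Each $X_I$ has the form $(F_1\times\dots\times F_{h+k})/G$, where $F_j$ is the preimage of an intersection of boundary divisors in the $j$-th factor. The characters of $\mu_6^{h+k}$ that are trivial on $G$ are those of the form $(\chi,\dots,\chi)$. Hence
$$
H^*(X_I)=\bigoplus_\chi\ \bigotimes_jH^*(F_j)_\chi .
\tag{$*$}
$$

First take $I=\emptyset$. The summand for $\chi_1$ is
$$
V=V_{\lambda_1}\otimes\dots\otimes V_{\lambda_h}\otimes H^{1,0}(E)^{\otimes k}.
$$
In it the type $(n-j,j)$ has multiplicity $\binom hj$. The summand for $\bar\chi_1$ is $\bar V$, and all other summands have types $(p,p)$. Since $h<n-1$, we get $h^{n-1,1}(X)=h$, and $h^{p,0}(X)=0$ for $0<p<n$.

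Next take $|I|=2$. Some $F_j$ lies in a ramification divisor, so only non-faithful $\chi$ occur in $(*)$. Since $h+k\ge3$, some other $F_j$ is a whole factor $S_\lambda$ or $E$. Its holomorphic forms of top degree have the faithful character $\chi_1$. Therefore $h^{n-2,0}(X_I)=0$. Proposition 3.2.2(b) now gives the required Hodge numbers of $Y$.

To see that $Y$ is simply connected, write $E=\mathbb C/\Lambda$. Then $X$ is the quotient of the simply connected space $\prod S_{\lambda_i}\times\mathbb C^k$ by $\Lambda^k\rtimes G$. Let $\zeta$ generate $\mu_6$. The group is generated by elements that act by $\zeta$ on the first factor and by $\zeta^{-1}$ on one other factor, followed by any lattice translation if that factor is $\mathbb C$.

All these elements have fixed points, because $\mu_6$ fixes the curve of index $6$ in $S_\lambda$. So $\pi_1(X)=1$ by Armstrong's theorem [Ar68]. Resolving quotient singularities does not change the fundamental group [Ko93, 7.8].

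Finally, $H^{n,0}(Y)\subset V$ is the tensor product of the lines $H^{2,0}(S_{\lambda_i})$ with a constant line. By Lemma 4.1.1(c) this period map is an immersion. The Kodaira–Spencer map is therefore injective, and it is bijective by dimension. ∎

**Remark 4.2.2.** The hypothesis $h+k\ge3$ cannot simply be dropped. For $h=k=1$, the product of the line $x+t=\lambda$ with the point $s=1$ has an elliptic curve as its preimage. Proposition 3.2.2(b) then gives $h^{2,1}=2$, so this family of threefolds is not complete.

### 4.3. Monodromy

**Proposition 4.3.1.** *The monodromy group of $\mathcal Y\to U$ on $H^n(Y;\mathbb C)$ contains no unipotent element other than the identity.*

*Proof.* This local system is semisimple [De71], and contains $V$ and $\bar V$. We first show that all its other constituents have finite monodromy. By Proposition 3.2.2(c) and formula $(*)$, it suffices to consider $H^*(F_j)_\chi$ for non-faithful $\chi$.

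If $F_j$ is $E$ or a finite set, the claim is clear. If $F_j=S_\lambda$, the non-faithful eigenspaces together form polarizable integral variations of types $(p,p)$. These have finite monodromy.

The remaining case is the preimage of a component of $D\subset B_\lambda$. It is a cyclic cover of $\mathbb P^1$ of degree at most three. Over the line $x+t=\lambda$ it has three branch points, and over each of the other components it has at most two. Its eigenspaces in $H^1$ thus have rank at most one. A rank one summand of a polarizable integral variation has finite monodromy [De71].

Now let $\gamma$ be a unipotent element of the monodromy group. It acts trivially on each constituent with finite monodromy. On $V$ it acts as a tensor product $\gamma_1\otimes\dots\otimes\gamma_h$. All eigenvalues of this product are equal, so each $\gamma_i$ has a single eigenvalue. A cocompact Fuchsian group has no parabolic elements, so each $\gamma_i$ is scalar by Lemma 4.1.1(c).

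Thus $\gamma$ is both scalar and unipotent on $V$. It is therefore trivial on $V$ and on $\bar V$, and semisimplicity gives $\gamma=1$. ∎

*Proof of Theorem 1.2.* Part (a) is Proposition 4.2.1.

For (b), a family of deformations of $Y$ over a curve maps to a component $\mathcal M$ of the moduli stack. By Lemma 2.3.1, the monodromy group of $\mathcal M$ has a subgroup of finite index that is contained in the monodromy group of $U$. The monodromy about a puncture is quasi-unipotent [Sc73]. Some positive power of it is thus unipotent and lies in this subgroup. That power is trivial by Proposition 4.3.1.

Part (c) follows from Proposition 2.2.2. ∎

## 5. An example in dimension three

### 5.1. A fibration in double planes

Let $G\subset PGL_2(\mathbb C)$ now denote the tetrahedral group, acting on $Z=\mathbb P^1$ and on its tangent bundle $L$. Sections of $L^k$ are binary forms of degree $2k$. We use Klein's invariants
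$$
e=uv(u^4-v^4)\in H^0(L^3)^G,
\qquad
H=u^8+14u^4v^4+v^8\in H^0(L^4)^G .
$$
The six zeros of $e$ form the orbit with stabilizers of order two. The eight zeros of $H$ form the two orbits with stabilizers of order three. The function $H^3/e^4$ is the quotient map for the octahedral group, with critical values $0$, $108$ and $\infty$.

Put $a=\alpha H$, where $\alpha\ne0$ and $16\alpha^3\ne-1$. Then $\delta=4a^3+27e^4$ has $24$ simple zeros, forming two free $G$-orbits.

Let $P\to Z$ be the $\mathbb P^2$-bundle compactifying $L^2\oplus L^3$, with fiber coordinates $\xi\in L^2$ and $\eta\in L^3$. Let $W\to P$ be the double cover
$$
w^2=(\eta^2-\xi^3)(\eta^2-\xi^3-a\xi-e^2),
\qquad w\in L^6 .
\tag{5.1.1}
$$
The relative form $d\xi\wedge d\eta/w$ takes values in $L^{-1}=K_Z$. It therefore defines a $G$-invariant generator $\Omega$ of the dualizing sheaf of $W$.

The fibers are birational to the elliptic K3 surfaces that Elkies [El08] attaches to the Shimura curve of discriminant six. We do not use this identification.

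**Proposition 5.1.2.** *There is a projective $G$-equivariant crepant resolution $X\to W$. The fibers of $\pi\colon X\to Z$ are K3 surfaces. They have one node over each zero of $\delta$, two nodes over each zero of $a$, and no other singularities.*

*Proof.* Let $D_1$ and $D_2$ be the surfaces defined by the two factors in (5.1.1). The surface $D_2$ is smooth, since it is a Weierstrass fibration with reduced discriminant. The surface $D_1$ is singular along the section $\Sigma=\{\xi=\eta=0\}$.

The normalization of $D_1$ has fiber coordinate $\tau=\eta/\xi$. On it, $D_2$ cuts out the divisor $7O+\Gamma$, where $O$ is the section $\tau=\infty$ and
$$
\Gamma=\{a\tau^2+e^2=0\}.
$$
The curve $\Gamma$ is smooth, apart from nodes at $\tau=e=0$.

*Step 1.* Blow up the common curve of $D_1$ and $D_2$ over $O$ seven times in succession. Each blow-up leaves the two surfaces smooth there, and subtracts $O$ from their intersection divisor. Also blow up $\Sigma$ once, with exceptional divisor $F$.

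Every center is a smooth curve along which the branch divisor has generic multiplicity two. Hence the double cover $W_1$ branched along the strict transforms is crepant over $W$. Away from $F$, it is singular only along $\Gamma$, with transversal type $A_1$.

In the chart $\eta=\xi\tau$, the equation of $W_1$ is
$$
w_1^2=p(cp-\nu),
\qquad
p=\tau^2-\xi,\quad c=a+\xi^2,\quad\nu=a\tau^2+e^2 .
$$
In the chart $\xi=\eta\rho$ it is
$$
w_2^2=(1-\eta\rho^3)(\eta^2-\eta^3\rho^3-a\eta\rho-e^2).
$$
The preimage of $F$ has two components $F_\pm$. The $G$-invariant rational function $w/(e\eta)$ takes the values $\pm i$ on them, so each is $G$-invariant. The singular points of $W_1$ over $F$ lie over $e=0$, at $\tau=0$ and at $\rho=0$. Near them $a$ is a unit and $e$ is a coordinate on $Z$.

*Step 2.* Blow up the Weil divisor $F_+$. This changes $W_1$ only at the points just listed.

At $\rho=0$, put $w'=w_2(1-\eta\rho^3)^{-1/2}$ and $\rho'=\eta-\eta^2\rho^3-a\rho$. The equation becomes
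$$
(w'-ie)(w'+ie)=\eta\rho',
$$
and $F_+$ is the plane $\eta=w'-ie=0$. The blow-up is a small resolution of this node, and it also resolves the fiber.

At $\tau=0$, use the coordinates
$$
x,y=2cp-\nu\pm2\sqrt c\,w_1,
\qquad
\nu_1,\nu_2=\sqrt a\,\tau\pm ie .
$$
The equation becomes $xy=\nu_1^2\nu_2^2$, and $F_+$ is given by $x=\nu_1^2$, $y=\nu_2^2$. In the chart $y-\nu_2^2=\kappa(x-\nu_1^2)$, the blow-up is
$$
\kappa x+\nu_2^2=0 .
$$
The other chart is symmetric. So the blow-up is small. Since $2ie=\nu_1-\nu_2$, each chart is the product of an $A_1$ surface with a disc in $Z$.

*Step 3.* The singular locus is now a smooth curve of transversal $A_1$ singularities. Blowing it up gives $X$. All the steps are projective, crepant and equivariant.

It remains to describe the fibers. The general one is the minimal resolution of a double plane whose sextic has simple singularities, so it is a K3 surface. Steps 2 and 3 show that the fibers over $e=0$ are smooth. Over a zero of $\delta$, the node of the second cubic lies off the first cubic, and gives one node.

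Over a zero of $a$, the curve $\Gamma$ is simply tangent to the fiber. Near this point Step 3 amounts to blowing up $\Gamma$ in the base of the double cover. That produces one node on the fiber, away from the branch locus, and hence two nodes on the double cover. ∎

By [BKR01], the $G$-Hilbert scheme gives a projective crepant resolution $Y\to X/G$. Carrying out the construction over $\mathbb C(\alpha)$ and spreading out, we obtain a family $\mathcal Y\to U$ over a dense open subset of the $\alpha$-line.

**Lemma 5.1.3.** *$Y$ is a Calabi–Yau threefold, and $b_3(Y)=\dim H^3(X;\mathbb Q)^G$.*

*Proof.* A non-trivial element of $G$ has all its fixed points in the fibers over its two fixed points in $Z$. If it acts by $\zeta$ on the fiber of $L$ there, then it multiplies $(\xi,\eta,w)$ by $(\zeta^2,\zeta^3,1)$.

For order three we have $a=0$, and the fixed curve in $W$ is
$$
\xi=0,\qquad w^2=\eta^2(\eta^2-e^2).
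$$
For order two we have $e=0$, and the fixed curve is
$$
\eta=0,\qquad w^2=\xi^4(\xi^2+a).
$$
Both are rational. The curves contracted by $X\to W$ are rational too. So the twisted sectors have no odd cohomology, and [Ya04] gives the formula for $b_3$.

The threefold $X$ is simply connected, being fibered over $\mathbb P^1$ with simply connected general fiber and reduced fibers. The group $G$ is generated by elements with fixed points. As before, [Ar68] and [Ko93] give $\pi_1(Y)=1$. Then $h^{1,0}=0$, and $h^{2,0}=0$ by Serre duality. ∎

### 5.2. The third Betti number

**Proposition 5.2.1.** *We have $b_3(Y)\le4$.*

*Proof.* The fibers of $\pi$ have no odd rational cohomology, so $H^3(X;\mathbb Q)=H^1(Z,R^2\pi_*\mathbb Q)$.

Remove from $Z/G=\mathbb P^1$ the three branch points and the two images of the zeros of $\delta$. Let $j$ be the inclusion of the complement. There $R^2\pi_*\mathbb Q$ descends to a local system $\mathbb V$ of rank $22$. By the local invariant cycle theorem, the $G$-invariant direct image of $R^2\pi_*\mathbb Q$ surjects onto $j_*\mathbb V$. The kernel is supported at points. Hence
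$$
H^3(X;\mathbb Q)^G=H^1(\mathbb P^1,j_*\mathbb V).
$$

We exhibit a local subsystem $\mathbb N\subset\mathbb V$ of rank $19$. A general fiber is a double cover of the plane blown up $7+1+2$ times. Pullback gives $11$ independent classes.

The line at infinity meets each cubic to order three at $O$. Its strict transform and the first six exceptional curves over $O$ form an $E_7$ configuration of $(-2)$-curves, disjoint from the branch curve. This lifts to two disjoint $E_7$ configurations, and the differences of corresponding curves give $7$ independent anti-invariant classes. The class $F_+-F_-$ is anti-invariant, has square $-6$, and is orthogonal to these seven. This makes $19$ classes in all.

The two $E_7$ configurations are distinguished by the values $\pm1$ of the invariant function $w/\xi^3$ over the line at infinity. The curves $F_\pm$ are also individually invariant. So the only monodromy on $\mathbb N$ interchanges the two exceptional curves over $\Gamma$.

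The normalization of $\Gamma$ is the double cover $r^2=-a$ of $Z$, where $r=e/\tau\in L^2$. An involution in $G$ acts trivially on the fiber of $L^2$ at each of its fixed points. Hence the resulting double cover of $Z/G$ can be branched only at the two points of order three. It follows that $H^1(\mathbb P^1,j_*\mathbb N)=0$.

By semisimplicity, $\mathbb V$ is the sum of $\mathbb N$, a constant system, and a system $\mathbb T$ of rank $d\le3$ with no invariants or coinvariants. The Euler characteristic formula gives
$$
\dim H^1(\mathbb P^1,j_*\mathbb T)=\sum_z\operatorname{rank}(\gamma_z-1)-2d,
$$
where $\gamma_z$ runs through the five local monodromies on $\mathbb T$. At the two points coming from $\delta$, the monodromy on $\mathbb V$ is a reflection, so the rank is at most one. At each of the other three it is at most $d$.

Thus $b_3(Y)\le3d+2-2d\le5$. Since $b_3(Y)$ is even, it is at most four. ∎

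### 5.3. The volume

**Proposition 5.3.1.** *The function $\|\Omega\|^2$ on $U$ is bounded above and away from zero on each bounded subset of the $\alpha$-line. The same holds for $|\alpha|^{1/2}\|\Omega\|^2$ on the set $|\alpha|\ge1$.*

*Proof.* For complex numbers $(a,e)\ne(0,0)$, let $v(a,e)$ be the squared norm of $d\xi\wedge d\eta/w$ on the surface (5.1.1). Rescaling the coordinates gives $v(s^4a,s^3e)=|s|^{-2}v(a,e)$. So
$$
v(a,e)\,\bigl(|a|^{1/2}+|e|^{2/3}\bigr)
$$
is invariant under this scaling.

Fix one admissible value of $\alpha$. Up to scaling, every pair $(a,e)$ occurs over some point of $Z$. The displayed expression defines a positive continuous function on $Z$. Indeed, the fibers of $X$ have only nodes, which admit a local simultaneous resolution after a double base change. By compactness of $Z$, the expression lies between two positive constants.

Integration over $Z$ now shows that $\|\Omega\|^2$ is comparable, uniformly in $\alpha$, to
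$$
\Phi(\alpha)=\int_Z\frac1{|\alpha|^{1/2}|H|^{1/2}+|e|^{2/3}} .
$$
The integrand is a density on $Z$, because $H$ and $e$ are sections of $L^4$ and $L^3$. Both $\int_Z|e|^{-2/3}$ and $\int_Z|H|^{-1/2}$ are finite, since $e$ and $H$ have simple zeros.

For $|\alpha|\le R$ we have
$$
0<\Phi(R)\le\Phi(\alpha)\le\int_Z|e|^{-2/3}.
$$
For $|\alpha|\ge1$ we have
$$
0<\Phi(1)\le|\alpha|^{1/2}\Phi(\alpha)\le\int_Z|H|^{-1/2}.
$$
These are the required bounds. ∎

*Proof of Theorem 1.3.* Suppose that the Kodaira–Spencer map of $\mathcal Y\to U$ vanished identically. Then $\log\|\Omega\|^2$ would be harmonic. By Proposition 5.3.1 it would extend to a harmonic function on $\mathbb C$ tending to $-\infty$ at infinity. This contradicts the maximum principle.

Together with Proposition 5.2.1, this shows that $h^{2,1}(Y)=1$ and that the Kodaira–Spencer map is generically bijective.

Lemma 2.2.3 applies at every puncture of $U$, using $\Omega$ at the finite punctures and $\alpha^{1/4}\Omega$ at infinity. So there is a finite cover $C$ of the projective $\alpha$-line on which the pullback of $\omega_{WP}$ is bounded by a Kähler form.

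Now consider any family of deformations of $Y$ over a base $T$. It maps to a one-dimensional component $\mathcal M$ of the moduli stack. If this map is not dominant, then $\omega_{WP}=0$ on $T$.

Otherwise take $U'\to\mathcal M$ as in Lemma 2.3.1. A suitable component of $T\times_{\mathcal M}U'\times_{\mathbb P^1}C$ dominates $T$. Choose a smooth dense open subset $T'$ of it, and a smooth compactification to which the map $T'\to C$ extends. The Weil–Petersson form on $T'$ is pulled back from $C$, so it is bounded by a Kähler form on the compactification. Lemma 2.2.1 shows that $T$ has finite diameter. ∎

## References

[Ar68] M. A. Armstrong, *The fundamental group of the orbit space of a discontinuous group*, Proc. Cambridge Philos. Soc. 64 (1968).

[BKR01] T. Bridgeland, A. King and M. Reid, *The McKay correspondence as an equivalence of derived categories*, J. Amer. Math. Soc. 14 (2001).

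[Bu20] D. Burek, *Higher dimensional Calabi–Yau manifolds of Kummer type*, Math. Nachr. 293 (2020).

[CH07] S. Cynk and K. Hulek, *Higher-dimensional modular Calabi–Yau manifolds*, Canad. Math. Bull. 50 (2007).

[CvS19] S. Cynk and D. van Straten, *Picard–Fuchs operators for octic arrangements I: the case of orphans*, Commun. Number Theory Phys. 13 (2019).

[DHZ01] D. Dais, C. Haase and G. Ziegler, *All toric local complete intersection singularities admit projective crepant resolutions*, Tohoku Math. J. 53 (2001).

[De71] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

[DM86] P. Deligne and G. D. Mostow, *Monodromy of hypergeometric functions and non-lattice integral monodromy*, Publ. Math. IHÉS 63 (1986).

[DHNT16] C. Doran, A. Harder, A. Novoseltsev and A. Thompson, *Calabi–Yau threefolds fibred by mirror quartic K3 surfaces*, Adv. Math. 298 (2016).

[El08] N. Elkies, *Shimura curve computations via K3 surfaces of Néron–Severi rank at least 19*, Algorithmic Number Theory (ANTS VIII), Springer, 2008.

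[GvG10] A. Garbagnati and B. van Geemen, *The Picard–Fuchs equation of a family of Calabi–Yau threefolds without maximal unipotent monodromy*, Int. Math. Res. Not. (2010).

[Gr70] P. Griffiths, *Periods of integrals on algebraic manifolds III*, Publ. Math. IHÉS 38 (1970).

[KKMS73] G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, *Toroidal embeddings I*, Lecture Notes in Math. 339, Springer, 1973.

[Ko93] J. Kollár, *Shafarevich maps and plurigenera of algebraic varieties*, Invent. Math. 113 (1993).

[Mo93] D. Morrison, *Compactifications of moduli spaces inspired by mirror symmetry*, Astérisque 218 (1993).

[OV07] H. Ooguri and C. Vafa, *On the geometry of the string landscape and the swampland*, Nuclear Phys. B 766 (2007).

[Ro10] J. C. Rohde, *Maximal automorphisms of Calabi–Yau manifolds versus maximally unipotent monodromy*, Manuscripta Math. 131 (2010).

[Sc73] W. Schmid, *Variation of Hodge structure: the singularities of the period mapping*, Invent. Math. 22 (1973).

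[SXZ13] M. Sheng, J. Xu and K. Zuo, *Maximal families of Calabi–Yau manifolds with minimal length Yukawa coupling*, Commun. Math. Stat. 1 (2013).

[Ta15] S. Takayama, *On moderate degenerations of polarized Ricci-flat Kähler manifolds*, J. Math. Sci. Univ. Tokyo 22 (2015).

[Ti87] G. Tian, *Smoothness of the universal deformation space of compact Calabi–Yau manifolds and its Petersson–Weil metric*, Mathematical Aspects of String Theory, World Scientific, 1987.

[To15] V. Tosatti, *Families of Calabi–Yau manifolds and canonical singularities*, Int. Math. Res. Not. (2015).

[VZ05] E. Viehweg and K. Zuo, *Complex multiplication, Griffiths–Yukawa couplings, and rigidity for families of hypersurfaces*, J. Algebraic Geom. 14 (2005).

[Wa97] C.-L. Wang, *On the incompleteness of the Weil–Petersson metric along degenerations of Calabi–Yau manifolds*, Math. Res. Lett. 4 (1997).

[Ya04] T. Yasuda, *Twisted jets, motivic measures and orbifold cohomology*, Compos. Math. 140 (2004).
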